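\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\e}{\mathbf e}
\newcommand{\inv}{^{-1}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title[Galois groups of quantum connections]
{Differential Galois groups of the quantum Toda lattice and of flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the differential Galois group of the equivariant quantum
connection of every flag variety $G/P$ at a generic equivariant parameter.
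It is a full special linear, symplectic or orthogonal group unless $P$ is
minuscule or $G/P$ is a Lagrangian Grassmannian. For $G/B$, where the
connection is the quantum Toda lattice, we find all parameters at which the
identity component acts irreducibly, and we compute the group at each of
them. This includes the non-equivariant case. We also extend Siegel's
theorem on the values of $J_0$ and $J_0'$ to Whittaker functions in all types.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
The small quantum cohomology of a flag variety $X=G/P$ defines an
integrable system of linear differential equations
\begin{equation}\label{e:intro}
q_j\frac{\partial y}{\partial q_j}=\varpi_j * y,
\end{equation}
the quantum connection. It has rank $n=\dim H^*(X)$ and depends on an
equivariant parameter $\lambda\in\Lie(T)$. For $P=B$ it is the quantum Toda
lattice of the Langlands dual group, with spectral parameter $\lambda$
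\cite{Kim}. The algebraic relations among the solutions of \eqref{e:intro}
are governed by its differential Galois group $\G\subset SL_n$. Our aim is
to compute this group.

For $X=\mathbb P^1$ the system reduces to
$(q\frac{d}{dq})^2S=(\lambda^2+q)S$, a form of Bessel's equation of order
$2\lambda$. Here $\G=SL_2$ unless the order lies in $\frac12+\Z$
\cite{Kol}. The exceptional orders are those for which
$s=\exp(2\pi\sqrt{-1}\lambda)\in SL_2$ is conjugate to $-s$.

\subsection{}
Projective spaces and quadrics lead to hypergeometric equations, whose
groups were computed by Katz \cite{Ka1,Ka2}. For minuscule $P$, Lam and
Templier \cite{LT} identified \eqref{e:intro} with a deformation of the
rigid connection of Frenkel and Gross \cite{FG}, whose Galois group lies in
the image of $G$. See also \cite{GM,KS}, and \cite{CGZ} for the corresponding
exponential sums. All of these are equations in one variable with a very
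special singularity at infinity.

Beyond these cases, Braverman, Etingof and Gaitsgory \cite{BEG} proved that
the Galois group of a quantum integrable system is reductive at a generic
eigenvalue, and asked which groups occur. We know of no earlier
determination of $\G$ for the quantum Toda lattice in rank at least two.

\subsection{}
We show that the small groups found in the minuscule case are exceptional.
For generic $\lambda$, Theorem~\ref{t:GP} determines $\G$ for every $G/P$.
The Lagrangian Grassmannians give half-spin groups, and all other
non-minuscule cases give $SL_n$, $Sp_n$ or $SO_n$. By Chow's mirror theorem
\cite{Chow} these are also the Galois groups of the Gauss--Manin systems of
Rietsch's mirrors.

For $G/B$ we allow any $\lambda$. Theorem~\ref{t:GB} says that the identity
component of $\G$ is irreducible exactly when $s$ is not conjugate to $zs$
for any central $z\neq1$, and that it is then $SL_n$, $Sp_n$ or $SO_n$
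according to an explicit rule. At $\lambda=0$ its Lie algebra is the one
which Looijenga and Lunts \cite{LL} obtained from the Lefschetz operators on
$H^*(G/B)$. In Section~\ref{s:Siegel} we combine this with Rietsch's integral
formula \cite{R2} to generalize Siegel's algebraic independence theorem
\cite{Si}.

Two questions are left open. We do not treat special values of $\lambda$
when $P\ne B$, and for the exceptional $\lambda$ in the case $P=B$ we only
count the irreducible constituents.

\subsection{}
Both main proofs project the weights of $\G$ onto a finite subset of a
quadric. For $G/P$ this subset is a Weyl group orbit, and it comes from the
monodromy at $q=0$. For $G/B$ it is the spectrum of the quantum cohomology
ring, it comes from the singularity at infinity, and the quadric is a level
set of the Toda Hamiltonian. Section~\ref{s:quadric} shows that few
representations admit such a projection.

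Recognizing a group from a torus inside it is a method of Serre \cite{Se}
and of Gabber and Katz \cite{Ka2}. The use of a unique quadratic relation to
exclude tensor products has a classical counterpart in \cite{LL,Pa}. The use
of Perron--Frobenius theory in quantum cohomology goes back to \cite{R1}.

\section{Notation and Preliminaries}

Let $G$ be a simple, simply connected complex group of rank $r$ with centre
$Z$. Fix a maximal torus, a Borel subgroup and a proper parabolic subgroup
$T\subset B\subset P$, and put $\ft=\Lie(T)$. We write $\alpha_i$,
$\alpha_i^\vee$, $\varpi_i$ for the simple roots, simple coroots and
fundamental weights, and $\rho=\sum\varpi_i$. The Weyl groups are
$W_P\subset W$, with length function $\ell$ and longest element $w_0\in W$.

Put $X=G/P$, $N=\dim X$ and $n=|W/W_P|$. Let $J$ be the set of nodes not in
the Levi subgroup of $P$. Then $c_1=c_1(X)=\sum_{j\in J}d_j\varpi_j$ with all
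$d_j\ge2$. For $P=B$ all $d_j$ equal $2$. The quantum parameters $q_j$,
$j\in J$, have degree $d_j$, and $\theta_j=q_j\partial/\partial q_j$. For
$\nu\in\ft$ we put
\[
q^\nu=\prod_{j\in J} q_j^{\varpi_j(\nu)},\qquad
\e(\nu)=\exp(2\pi\sqrt{-1}\,\nu)\in T.
\]
Throughout, $s=\e(\lambda)$. We call $\lambda\in\ft$ \emph{generic} if the
$\alpha_i(\lambda)$ are algebraically independent over $\Q$.

An irreducible representation of a semisimple Lie algebra is
\emph{minuscule} if its weights form one Weyl group orbit. We recall that
each edge of the convex hull of a Weyl group orbit is parallel to a root.

\section{The quantum connection}

\subsection{}
Specializing $H_T^*(X)$ at $\lambda\in\ft$ gives
\[
H_\lambda=\C[\ft]^{W_P}\big/\big(f-f(\lambda) : f\in\C[\ft]^W\big),
\]
with Schubert basis $\sigma_w$ indexed by minimal coset representatives. For
$\mu$ in the span of the $\varpi_j$, $j\in J$, let $A_\mu(q,\lambda)$ be
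quantum multiplication by $\mu$. By the quantum Chevalley formula
\cite{FW,Mi},
\begin{equation}\label{e:chev}
A_\mu(q,\lambda)=D_\mu(\lambda)+A_\mu(q,0),\qquad
D_\mu(\lambda)\sigma_w=(w\mu)(\lambda)\,\sigma_w .
\end{equation}
The $(v,w)$ entry of $A_{\varpi_j}(q,0)$ is a polynomial in $q$ with
nonnegative integer coefficients, homogeneous of degree $\ell(w)+1-\ell(v)$.
In particular $A_\mu$ is traceless. The $A_\mu$ commute and are self-adjoint
for the Poincar\'e pairing. The quantum connection is the integrable system
\begin{equation}\label{e:system}
\theta_jy=A_{\varpi_j}(q,\lambda)\,y,\qquad j\in J.
\end{equation}
It depends only on the orbit $W\lambda$. Let $V=V_\lambda$ be its space of
solutions. We write $V\cong V'$ if two systems are gauge equivalent over
$\C(q)$.

Put $C(q)=A_{c_1}(q,0)$. Cheong and Li \cite{CL} proved that the nonnegative
matrix $C(1,\dots,1)$ is irreducible, and that its eigenvalues of maximal
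modulus are its spectral radius times the $d$-th roots of unity, where
$d=\gcd(d_j)$.

\begin{lem}\label{l:dual}
If all $d_j$ are even then $V_\lambda^*\cong V_{-\lambda}$. If moreover
$w_0\varpi_j=-\varpi_j$ for all $j\in J$, then $V_\lambda$ carries a
nondegenerate flat bilinear form of symmetry $(-1)^N$.
\end{lem}

\begin{proof}
The map $\iota:H_\lambda\to H_{-\lambda}$, $f(x)\mapsto f(-x)$, multiplies
$\sigma_w$ by $(-1)^{\ell(w)}$. As the $d_j$ are even,
$\iota A_\mu(q,\lambda)=-A_\mu(q,-\lambda)\iota$. Hence
$\int_X y\cdot\iota y'$ is constant for $y\in V_{-\lambda}$ and
$y'\in V_\lambda$. Under the second assumption the diagram automorphism
$-w_0$ preserves $P$ and fixes each $\varpi_j$ and $q_j$, so it identifies
the systems for $\lambda$ and $-\lambda$. The resulting form is
$\int_X y\cdot(y'\circ w_0)$, and $\int_Xf\circ w_0=(-1)^N\int_Xf$.
\end{proof}

\subsection{The full flag variety}\label{s:full}
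For $P=B$ we use four further known facts.
\begin{enumerate}
\item The function $S=\int_Xy$ solves the quantum Toda lattice, and all its
solutions arise in this way \cite{Kim}. For $\lambda=0$ the components of
$y$ are $\Q[q]$-linear combinations of the $\theta$-derivatives of $S$, and
conversely.
\item Let $\partial_i=\alpha_i\inv(1-s_i)$ be the divided difference
operator. The Chevalley formula reads
\[
A_\mu=\mu+\sum_i\mu(\alpha_i^\vee)\,q_i\partial_i
+\sum_\beta \mu(\beta^\vee)\,q^{\beta^\vee}\partial_{s_\beta},
\]
where $\beta$ runs over certain positive non-simple roots.
\item The ring $qH^*(G/B)$ is a domain \cite{Kos}, see also \cite{LS}. It is
generated by divisors over $\C[q]$.
\item If $\e(\nu)\in Z$ then
\begin{equation}\label{e:shift}
V_{\lambda+\nu}\cong q^\nu V_\lambda .
\end{equation}
The equivalence is the shift operator of \cite{BMO} for the cocharacter
$\nu$ of $T/Z$, see \cite[Theorem 3.14, Corollary 3.16]{Ir}. It is polynomial
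in $q$ for degree reasons. The factor $q^\nu$ comes from the normalization by
the minimal section class, and is trivial when $\e(\nu)=1$.
\end{enumerate}

Let $\Sigma(q)\subset\ft$ be the joint spectrum of the $A_\mu(q,0)$. By (3)
it consists of $n$ distinct points $x_a(q)$ for general $q$. The eigenvalues
of $C(q)$ are $u_a=2\rho(x_a)$. Let $Q$ be the Killing form on $\ft$.

\begin{lem}\label{l:spectrum}
We have $\theta_iu_a=\varpi_i(x_a)$. Hence the $u_a$ are distinct on a dense
Zariski open set $U\subset(\C^*)^r$. For $q\in U$ the form $Q$ is constant on
$\Sigma(q)$, and the leading form of any nonzero polynomial of degree at most
$2$ vanishing on $\Sigma(q)$ is a multiple of $Q$.
\end{lem}

\begin{proof}
Integrability gives $\theta_iA_{\varpi_j}=\theta_jA_{\varpi_i}$, and so
$\theta_i\varpi_j(x_a)=\theta_j\varpi_i(x_a)$. Homogeneity gives
$2\sum_j\theta_jx_a=x_a$. The formula follows. The element of the quantum
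ring defined by $Q$ has degree $2$ and vanishes at $q=0$, so it is a linear
form in $q$. A polynomial vanishing on $\Sigma(q)$ is zero in the reduced
quantum ring at $q$, so its leading form is zero in $H^*(G/B)$. In degrees at
most $2$ the only such forms are the multiples of $Q$.
\end{proof}

\section{The Galois group and the singularity at infinity}

\subsection{}\label{s:galois}
Let $\G\subset SL(V)$ be the differential Galois group of \eqref{e:system}
over $\C(q)$, with identity component $\G^\circ$ and Lie algebra $\g$. We
use the following standard facts \cite{Ka1,vdPS}.
\begin{enumerate}
\item The Galois group of the restriction to a curve in $(\C^*)^J$ is a
subgroup of $\G$, and equivalences restrict to such curves.
\item The monodromy lies in $\G$. It maps onto $\G/\G^\circ$, because a
single-valued algebraic function is rational. So $\G/\G^\circ$ is abelian,
and each of its characters is afforded by a function $q^\nu$ with $\nu$
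rational.
\item The Galois group of a system in one variable $t$ contains the formal
monodromy and the exponential torus at $t=\infty$. In particular, if the
formal solutions have exponential parts $e^{u_at}$, then its Lie algebra
contains a semisimple element acting on them by the scalars $u_a$.
\end{enumerate}

Let $L$ be the grading operator, $L\sigma_w=\ell(w)\sigma_w$. Writing
$t\cdot q=(t^{d_j}q_j)_j$, we have
\begin{equation}\label{e:homog}
t^LA_\mu(t\cdot q,\lambda)\,t^{-L}=tA_\mu(q,\lambda/t).
\end{equation}

\begin{lem}\label{l:limit}
Let $K=\C(q)$ with $\lambda$ fixed, or $K=\Q(q,\lambda)$ with $\lambda$ an
indeterminate. Suppose $M\subset K^n$ is a subspace stable under all
$\theta_j-A_{\varpi_j}(q,\lambda)$. Then some subspace of the same dimension
is stable under all $A_\mu(q,0)$ in the first case, and under all
$A_\mu(q,\lambda)$ in the second.
\end{lem}

\begin{proof}
In the first case $t^LM(t\cdot q)\subset K(t)^n$ is stable under
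$t\inv\theta_j-A_{\varpi_j}(q,\lambda/t)$, by \eqref{e:homog}. Intersect it
with $\mathcal O^n$, where $\mathcal O$ is the local ring of $K(t)$ at
$t=\infty$, and reduce modulo $t\inv$. In the second case do the same with
$t^LM(t\cdot q,t\lambda)$.
\end{proof}

\subsection{Rays}
By the \emph{ray} through $q$ we mean the curve $t\mapsto t\cdot q$. After
the gauge transformation $t^L$, the restriction of \eqref{e:system} to it is
\begin{equation}\label{e:ray}
t\frac{dy}{dt}=\big(tC(q)+L+D_{c_1}(\lambda)\big)y .
\end{equation}
So the coefficients of $t$ in the exponents at infinity are the eigenvalues
of $C(q)$.

\begin{lem}\label{l:ray}
For $P=B$ and $q\in U$, the system \eqref{e:ray} has a basis of formal
solutions $y_a\in t^{N/2}e^{u_at}\,\C[[t\inv]]^n$.
\end{lem}

\begin{proof}
Since the $u_a$ are distinct, there is a basis of this form in which $N/2$ is
replaced by the diagonal entries of $L+D_{c_1}(\lambda)$ in an eigenbasis of
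$C(q)$. This eigenbasis is orthogonal for the non-equivariant Poincar\'e
pairing, and $L-N/2$ is skew. So $L$ contributes $N/2$. The diagonal entries
of $D_{c_1}(\lambda)$ are the derivatives at $\epsilon=0$ of the eigenvalues
of $A_{c_1}(q,\epsilon\lambda)$. They are linear and $W$-invariant in
$\lambda$, hence zero.
\end{proof}

\subsection{Curves with two exponentials}
Let $P=B$. Fix a node $i$ and an integer $k\ge5$, and put
$\eta=\rho-\varpi_i$ and $\gamma=\alpha_i-k\eta$.

\begin{lem}\label{l:two}
On the curve $q_j=t^{\gamma(\alpha_j^\vee)}$ the exponential parts at
$t=\infty$ are $e^{2t}$ and $e^{-2t}$. The eigenvalues of the formal
monodromy are the numbers $-\eta(ws)^{-k}$, $w\in W$.
\end{lem}

\begin{proof}
We have $q_i=t^2$, and $\gamma(\beta^\vee)\le3-k$ for all other positive
roots $\beta$. The system is therefore
\[
t\frac{dy}{dt}=\big(\alpha_i-k\eta+2t^2\partial_i+O(t^{3-k})\big)y .
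\]
The ring $H_\lambda$ is free over its $s_i$-invariants, with basis
$1,\alpha_i$. Write $y=tf+\alpha_ig$ with $f,g$ invariant. Since
$\partial_iy=2g$, we obtain
\[
t\frac{d}{dt}\binom fg=\left(t\begin{pmatrix}0&4\\1&0\end{pmatrix}
-\begin{pmatrix}1&0\\0&0\end{pmatrix}-k\eta+O(t\inv)\right)\binom fg .
\]
The first matrix has eigenvalues $\pm2$, and in its eigenbasis the second has
both diagonal entries equal to $\frac12$. By the splitting lemma the system
is formally a direct sum of two systems with matrices
$\pm2t-\frac12-k\eta+O(t\inv)$. The eigenvalues of $\eta$ are the
$\eta(w\lambda)$.
\end{proof}

\begin{cor}\label{c:twist}
Suppose $V_{\lambda'}\cong q^\nu V_\lambda$ with $\nu$ rational. Then
$z=\e(\nu)$ is central and $s'=\e(\lambda')$ lies in $zWs$.
\end{cor}

\begin{proof}
On the curve above $q^\nu=t^{\gamma(\nu)}$. Comparing formal monodromies, we
find for each $k\geq5$ some $w$ with $\alpha_i(z)=b_w^k$, where
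$b_w=\eta(zs)/\eta(ws')$. As $z$ has finite order, this $b_w$ is a root of
unity. Choosing $k$ divisible by the orders of all those $b_w$ which are
roots of unity gives $\alpha_i(z)=1$. So $z\in Z$. By \eqref{e:chev} the
joint eigenvalues of the monodromies of $V_\lambda$ around the divisors
$q_j=0$ are the points of $Ws\subset T$. Therefore $Ws'=zWs$.
\end{proof}

\section{Weights on a quadric}\label{s:quadric}

In this section $\g\subset\mathfrak{sl}(V)$ is any semisimple Lie algebra
acting irreducibly, $\fc$ is a Cartan subalgebra, and $\Omega\subset\fc^*$ is
the set of weights. Let $E$ be a vector space with a nondegenerate quadratic
form $Q$. A \emph{quadric projection} is a surjective linear map
$\pi:\fc^*\to E$ which is injective on $\Omega$ and for which $Q\circ\pi$ is
constant on $\Omega$. The bilinear form $(\ ,\ )_\pi$ of $Q\circ\pi$ has
radical $\ker\pi$. Expanding the quadratic form gives
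\begin{equation}\label{e:par}
\omega,\ \omega+\alpha,\ \omega+\alpha',\ \omega+\alpha+\alpha'\in\Omega
\quad\Longrightarrow\quad(\alpha,\alpha')_\pi=0 .
\end{equation}

\begin{lem}\label{l:product}
If $\pi$ is a quadric projection and $\g$ is not simple, then $E$ is an
orthogonal direct sum of nonzero subspaces $E_1,E_2$, and
$\pi(\Omega)=\Omega_1\times\Omega_2$ with $\Omega_i\subset E_i$ and $Q$
constant on $\Omega_i$.
\end{lem}

\begin{proof}
Write $\g=\g_1\oplus\g_2$, $V=V_1\otimes V_2$ and $E_i=\pi(\fc_i^*)$. The
differences of weights of $V_i$ span $\fc_i^*$, so $E_1\perp E_2$ by
\eqref{e:par}. The sum $E_1+E_2=E$ is direct because $Q$ is nondegenerate,
and $E_i\neq0$ because $\pi$ is injective on $\Omega$. The rest follows.
\end{proof}

\begin{lem}\label{l:simple}
Let $\pi$ be a quadric projection. Suppose $\g$ is simple, $V$ is minuscule,
and $\g$ is none of $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$,
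$\mathfrak{so}(V)$. Then $\dim V>2\rk\g$ and one of the following holds.
\begin{enumerate}
\item[(a)] Some linear form on $E$ takes exactly two values on $\pi(\Omega)$.
\item[(b)] $V=\bigwedge^k\C^m$ with $m\ge5$ and $m/2\le k\le m-2$. On
$\fc^*=\{y\in\C^m:\sum y_i=0\}$ we have $Q\circ\pi=\sum a_iy_i^2$ with all
$a_i\neq0$, and $\ker\pi$ is the line spanned by $(1/a_1,\dots,1/a_m)$.
\item[(c)] $\g$ has type $E_6$ or $E_7$, $\dim V$ is $27$ or $56$, and
$Q\circ\pi$ is a nonzero multiple of the Killing form.
\end{enumerate}
\end{lem}

\begin{proof}
Up to automorphisms, $V$ is a spin representation of $B_m$ with $m\ge3$, a
half-spin representation of $D_m$ with $m\ge5$, an exterior power as in (b),
or a representation as in (c). The inequality holds in each case. In the
classical cases let $e_i$ be the usual basis and $y_i$ the coordinates, and
let $a,b,c,d$ denote distinct indices. Each $y_i$ takes two values on
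$\Omega$, so (a) holds if some $y_i$ vanishes on $\ker\pi$.

For $B_m$, \eqref{e:par} gives $(e_a,e_c)_\pi=0$. For $D_m$ it gives
$(e_a\pm e_b,e_c\pm e_d)_\pi=0$ for all signs, since a fifth coordinate can
fix the parity, and again $(e_a,e_c)_\pi=0$. So $Q\circ\pi=\sum a_iy_i^2$.
Some $a_i$ is nonzero, and then $y_i$ vanishes on $\ker\pi$.

For $\bigwedge^k\C^m$ we get $(e_a-e_b,e_c-e_d)_\pi=0$. Hence
$a_i=(e_i-e_b,e_i-e_c)_\pi$ does not depend on the distinct indices
$b,c\ne i$, and $Q(\pi(e_i-e_j))=a_i+a_j$. Thus $Q\circ\pi=\sum a_iy_i^2$,
and $y\in\ker\pi$ exactly when $a_iy_i$ is independent of $i$. If some $a_j$
vanishes, then any $y_i$ with $a_i\ne0$ vanishes on $\ker\pi$. If none does,
then either $\ker\pi=0$ or (b) holds.

For $E_6$ and $E_7$, the roots orthogonal to a root $\alpha$ form an
irreducible system, of type $A_5$ or $D_6$, spanning $\alpha^\perp$. So the
Weyl group is transitive on pairs of orthogonal roots. One such pair occurs
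in \eqref{e:par}, at the branch node, and hence all do. It follows that every
root is an eigenvector of $(\ ,\ )_\pi$ relative to the Killing form. As the
root system is irreducible, (c) holds.
\end{proof}

\section{Statement of the main theorems}

\begin{thm}\label{t:GB}
Let $P=B$, let $\lambda\in\ft$ be arbitrary, and put
$R=\{z\in Z: zs\in Ws\}$. Then $V$ is irreducible under $\G$, and under
$\G^\circ$ it is a sum of $|R|$ pairwise non-isomorphic irreducible
representations. Suppose $R$ is trivial.
\begin{enumerate}
\item If $s\inv\notin Z\cdot Ws$, then $\G=SL(V)$.
\item Otherwise $s\inv\in zWs$ for a unique $z\in Z$. Then $\G^\circ=SO(V)$
if $(-1)^N\rho(z)=1$, and $\G^\circ=Sp(V)$ if $(-1)^N\rho(z)=-1$. The group
$\G/\G^\circ$ is cyclic of the same order as $z$.
\end{enumerate}
In particular, for $\lambda=0$ the group $\G$ is $Sp_{|W|}$ if $N$ is odd and
$SO_{|W|}$ if $N$ is even.
\end{thm}

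\begin{thm}\label{t:GP}
Let $P$ be arbitrary and let $\lambda$ be generic.
\begin{enumerate}
\item If $J=\{j\}$ with $\varpi_j$ minuscule, then $\G$ is the image of $G$ in
the representation of highest weight $\varpi_j$.
\item If $G\cong Sp_{2r}$ with $r\ge2$ and $X$ is the Lagrangian
Grassmannian, then $\G$ is the image of $Spin_{2r+2}$ in a half-spin
representation.
\item In all other cases $\G=SL(V)$, unless $d_j$ is even and
$w_0\varpi_j=-\varpi_j$ for every $j\in J$. If these conditions hold, then
$\G=Sp(V)$ for $N$ odd and $\G=SO(V)$ for $N$ even.
\end{enumerate}
\end{thm}

\section{The Galois group of the quantum Toda lattice}

In this section $P=B$.

\begin{prop}\label{p:irr}
The first assertion of Theorem~\ref{t:GB} holds.
\end{prop}

\begin{proof}
By Lemma~\ref{l:limit}, a proper nonzero subrepresentation of $V$ would give
a proper nonzero ideal of the field $qH^*(G/B)\otimes_{\C[q]}\C(q)$. So $V$
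is irreducible under $\G$, and semisimple under $\G^\circ$. The algebra
$\operatorname{End}_{\G^\circ}(V)$ is the sum of the spaces
$\operatorname{Hom}_\G(V,\chi\otimes V)$ over the characters $\chi$ of
$\G/\G^\circ$. By Schur's lemma its dimension is the number of elements
$z=\e(\nu)$ of finite order with $V\cong q^\nu V$. These lie in $R$ by
Corollary~\ref{c:twist}, and every $z\in R$ occurs by \eqref{e:shift}. The
algebra is commutative, because by Lemma~\ref{l:ray} some element of $\g$ has
distinct eigenvalues.
\end{proof}

Assume from now on that $R$ is trivial. Then $\g$ is irreducible on $V$ and
traceless, hence semisimple.

\begin{prop}\label{p:proj}
For some $q\in U$ there is a quadric projection $\pi:\fc^*\to\ft$ with
$\pi(\Omega)=\Sigma(q)$.
\end{prop}

\begin{proof}
Label the $u_a$ holomorphically on a small ball in $U$. For every $q$ in the
ball, Lemma~\ref{l:ray} gives an element of $\fc$ with eigenvalues $u_a(q)$.
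So for some labelling $\omega_a$ of the weights, the vector $(u_a(q))_a$ lies
in the linear space $\{(\omega_a(\xi))_a:\xi\in\fc\}$. There are finitely
many labellings, and each imposes a closed analytic condition on $q$. Hence
one labelling works on the whole ball, and the derivatives $(\theta_iu_a)_a$
lie in the same linear space.

Fix $q$. By Lemma~\ref{l:spectrum} there are $\xi_i\in\fc$ with
$\omega_a(\xi_i)=\varpi_i(x_a)$. Put
$\pi(\omega)=\sum_i\omega(\xi_i)\alpha_i^\vee$, so that $\pi(\omega_a)=x_a$.
The same lemma shows that the $x_a$ span $\ft$ and that $Q$ is constant on
them.
\end{proof}

\begin{prop}\label{p:big}
The Lie algebra $\g$ is $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$ or
$\mathfrak{so}(V)$.
\end{prop}

\begin{proof}
If $\g$ were not simple, Lemma~\ref{l:product} would give a nonzero
degenerate quadratic form which is constant on $\Sigma(q)$. This contradicts
Lemma~\ref{l:spectrum}.

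By Lemma~\ref{l:two} there is $h\in\fc$ with exactly two eigenvalues on $V$.
Suppose $\omega(\alpha^\vee)\ge2$ for a weight $\omega$ and a root $\alpha$
of $\g$. Then $\omega$, $\omega-\alpha$ and $\omega-2\alpha$ are weights.
Since $\g$ is simple, $\alpha$ is nonzero on some Weyl conjugate of $h$,
which then has three eigenvalues. This is impossible, so $V$ is minuscule.

It remains to exclude the three cases of Lemma~\ref{l:simple}. In case (a) a
polynomial $(l-c)(l-c')$ with $l$ linear vanishes on $\Sigma(q)$. Then $Q$ is
a multiple of $l^2$, so $r=1$ and $\dim V=2$, contrary to $\dim V>2\rk\g$.
For the other cases we use $\dim V=|W|\ge(r+1)!$. In case (b) we have
$r=m-2$, but $\binom mk<(m-1)!$ for $m\ge5$. In case (c) we have $r\ge6$, but
$\dim V\le56$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:GB}]
Suppose $\g$ is symplectic or orthogonal. Its invariant form $b$ is unique up
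to a scalar, so $\G$ rescales $b$ by a character $\chi$ of $\G/\G^\circ$.
With Lemma~\ref{l:dual} this gives
$V_{-\lambda}\cong V_\lambda^*\cong q^\nu V_\lambda$ for some rational $\nu$.
By Corollary~\ref{c:twist}, $z=\e(\nu)$ is central and $s\inv\in zWs$.
Conversely, if $s\inv\in zWs$ with $z=\e(\nu)\in Z$, then \eqref{e:shift}
gives $V_\lambda^*\cong q^\nu V_\lambda$, so $\g$ preserves a nondegenerate
form. This proves (1).

In case (2), $z$ is unique because $R$ is trivial. The character $\chi$ has
the same order as $z$, and its kernel is $\G^\circ$ because
$\G\subset SL(V)$. Let $\epsilon=\pm1$ be the symmetry of $b$. Fix $q\in U$
and restrict to the curve $\tau\mapsto(\tau q_1,\dots,\tau q_r)$, which is
double covered by the ray via $\tau=t^2$. Let $m\in\G$ be the formal
monodromy at $\tau=\infty$. Since $q^\nu$ restricts to a multiple of
$\tau^{\rho(\nu)}$, we have $\chi(m)=\rho(z)=\pm1$.

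By Lemma~\ref{l:ray}, $m^2=(-1)^N$, and $my_a$ is a multiple of the solution
$y_c$ with $u_c=-u_a$. The exponential torus preserves $b$, so $y_a$ is
orthogonal to every basis vector other than this $y_c$. Thus
$b(y_a,my_a)\neq0$, and
\[
\rho(z)\,b(y_a,my_a)=b(my_a,m^2y_a)=(-1)^N\epsilon\, b(y_a,my_a).
\]
Hence $\epsilon=(-1)^N\rho(z)$.
\end{proof}

\section{Partial flag varieties}

Now $P$ is arbitrary and $\lambda$ is generic. The Frobenius method gives a
basis of solutions
\[
y_w\in q^{w\inv\lambda}\,\Q(\lambda)[[q]]^n,\qquad w\in W/W_P,
\]
in which the monodromy is diagonal. For $\mu\in\bigoplus_{j\in J}\Z\varpi_j$
let $\phi_\mu:T\to GL(V)$ act on $y_w$ by the character $w\mu$. The monodromy
around $q_j=0$ is $\phi_{\varpi_j}(s)$. Since $s$ generates a Zariski dense
subgroup of $T$, all $\phi_\mu(T)$ lie in $\G^\circ$. In particular the
monodromy lies in $\G^\circ$, so $\G$ is connected and $\rk\g\ge r$.

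\subsection{Positivity and irreducibility}

\begin{prop}\label{p:PF}
The characteristic polynomial of $A_{c_1}(q,\lambda)$ is irreducible over
$\Q(q,\lambda)$, and $V$ is irreducible under $\G$.
\end{prop}

\begin{proof}
For $q\in\R_{>0}^J$ and $\lambda\in\ft_\R$, the matrix $A_{c_1}(q,\lambda)$
is the sum of a real diagonal matrix and an irreducible nonnegative matrix.
By the Perron--Frobenius theorem its eigenvalue $u_+(q,\lambda)$ of largest
real part is real and simple.

Suppose the characteristic polynomial is a product of monic polynomials
$f_1,f_2\in\Q[q,\lambda][x]$. The closed sets $f_1(u_+)=0$ and $f_2(u_+)=0$
partition the connected space $\R_{>0}^J\times\ft_\R$. So we may assume
$f_1(u_+)=0$ everywhere. As $q\to0$, $u_+$ tends to
$\max_w(wc_1)(\lambda)$. Each of the $n$ distinct linear forms $wc_1$ attains
this maximum on an open set of $\lambda$. Therefore each $x-(wc_1)(\lambda)$
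divides $f_1|_{q=0}$, and $f_2=1$.

A subrepresentation of $V$ is spanned by some of the $y_w$, since
$\phi_{c_1}(T)$ has distinct weights. The ratios of the Pl\"ucker coordinates
of the corresponding subbundle lie both in $\C(q)$ and in the fraction field
of $\Q(\lambda)[[q]]$. So the subbundle is defined over $\Q(q,\lambda)$. By
Lemma~\ref{l:limit} and the first assertion, its rank is $0$ or $n$.
\end{proof}

Thus $\g$ is semisimple. Choose $\fc$ containing $d\phi_{c_1}(\ft)$, and let
$\pi:\fc^*\to\ft^*$ be the dual map. It sends the weights of $V$, counted
with multiplicity, bijectively to $Wc_1$. So it is a quadric projection for
the Killing form on $\ft^*$, and it maps the real span of $\Omega$ onto
$\ft_\R^*$.

Let $\Pi$ be the convex hull of $Wc_1$. Every point of $Wc_1$ is a vertex of
$\Pi$. Hence every weight of $V$ is extremal, and $V$ is minuscule. The face
of the convex hull of $\Omega$ lying over an edge of $\Pi$ has two vertices.
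So each edge of $\Pi$ is parallel to the image of a root of $\g$, as well as
to a root of $G$.

\subsection{The general case}

\begin{prop}\label{p:bigGP}
In case (3) of Theorem~\ref{t:GP}, $\g$ is $\mathfrak{sl}(V)$,
$\mathfrak{sp}(V)$ or $\mathfrak{so}(V)$.
\end{prop}

\begin{proof}
Suppose $\g$ is not simple. The roots of $G$ parallel to edges of $\Pi$ form
a $W$-stable set, which consists of all roots or of all roots of one length.
By Lemma~\ref{l:product} this set is a reducible root system. So $G$ has type
$B_r$ or $C_r$, and the edges are parallel to the coordinate axes. (For $r=2$
we may have to interchange the names $B_2$ and $C_2$.) Along an edge one
coordinate changes sign, so $c_1$ is proportional to $(1,\dots,1)$. This is
case (1) or (2) of the theorem.

So $\g$ is simple, and it suffices to exclude the cases of
Lemma~\ref{l:simple}.

(a) Let $\xi\in\ft$ take two values on $Wc_1$, with difference $\delta$. Then
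$x(\beta^\vee)\beta(\xi)\in\{0,\pm\delta\}$ for all $x\in Wc_1$ and all roots
$\beta$. There is a root of each length with $\beta(\xi)\ne0$. Hence
$|c_1(\beta^\vee)|$ takes only one nonzero value on the roots of each length.
If $G$ is simply laced, this makes $c_1$ a multiple of a minuscule weight. In
types $F_4$ and $G_2$, the same remark applied to the long and to the short
roots makes $c_1$ proportional both to a short root and to a long root, which
is absurd. In types $B_r$ and $C_r$, $c_1$ must be proportional to
$(1,0,\dots,0)$ or $(1,\dots,1)$. The only possibility outside cases (1) and
(2) of the theorem is the odd-dimensional quadric in type $B_r$. There
$\dim V=2r\le2\rk\g$, contrary to the lemma.

(b) The coordinates of a weight $y\in\Omega$ are $1-k/m$, taken $k$ times,
and $-k/m$. Since $Q$ is positive definite, the $a_i$ are real and
$a_i+a_j=Q(\pi(e_i-e_j))>0$ for $i\neq j$. Also $\sum1/a_i=0$. So exactly one
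$a_i$ is negative, say $a_m$. The edge graph of $\Pi$ is connected, so some
edge is parallel to $\pi(e_c-e_m)$ with $c\ne m$. The reflection in this
vector lies in $W$ and preserves $\pi(\Omega)$. Apply it to $\pi(y)$, where
$y\in\Omega$ has $y_c=y_m=1-k/m$. We find that
\[
y-\kappa(e_c-e_m)+\tau\,(1/a_1,\dots,1/a_m)\in\Omega,\qquad
\kappa=\frac{2(a_c-a_m)y_c}{a_c+a_m}>0,
\]
for some real $\tau$. As $3\le k\le m-2$, both values occur among the $y_i$
with $i\ne c,m$. These coordinates all move in the direction of $\tau$, so
$\tau=0$. But then the last coordinate exceeds $1-k/m$, a contradiction.

(c) Here $\pi$ is a similarity, so $r$ is $6$ or $7$ and $W$ contains the
reflections of a root system of type $E_r$. Hence $G$ has type $E_r$, and
$n\le56$ puts us in case (1) of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:GP}(3)]
If the stated conditions hold, we conclude by Lemma~\ref{l:dual} and
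Proposition~\ref{p:bigGP}. Conversely, suppose $\G\neq SL(V)$, so that
$V\cong V^*$. The weights of $\phi_{\varpi_j}(T)$ are then stable under
negation, which means $w_0\varpi_j=-\varpi_j$. By \eqref{e:ray} the spectrum
of $C(1,\dots,1)$ is also stable under negation. By the theorem of Cheong and
Li, $\gcd(d_j)$ is even.
\end{proof}

\subsection{The two exceptional cases}

We use the following observation. Let $\g$ be a subalgebra of full rank in a
simple Lie algebra $\mathfrak k$, acting irreducibly on a minuscule
representation of $\mathfrak k$. Then $\g=\mathfrak k$. Indeed, each edge of
the weight polytope is parallel to a root of $\g$. The edge directions
include all short roots of $\mathfrak k$ (all roots, if $\mathfrak k$ is
simply laced), and these root spaces generate $\mathfrak k$.

\begin{proof}[Proof of Theorem~\ref{t:GP}(1)]
By \cite{LT} the connection has coefficients in $\Lie(G)$, acting in the
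representation of highest weight $\varpi_j$. So $\g\subset\Lie(G)$. Since
$\g$ has rank at least $r$ and acts irreducibly, the observation applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:GP}(2)]
The Schubert classes are indexed by strict partitions
$r\ge p_1>\dots>p_l>0$. Multiplication by the divisor increases a part by one
with coefficient $2$, adds a new part $1$ with coefficient $1$, and removes a
part equal to $r$ with coefficient $q$ \cite{KT}.

Let $\psi_i,\psi_i^*$, $0\le i\le r$, be the creation and annihilation
operators on $\bigwedge\C^{r+1}$. Identify the class of $p$ with the even
element $\psi_{p_1}\cdots\psi_{p_l}\psi_0^{\varepsilon}\cdot1$, where
$\varepsilon\in\{0,1\}$ is the parity of $l$. Put $a=\psi_0^*+\psi_0$ and
$b=\psi_0^*-\psi_0$. With suitably numbered coordinates $\lambda_i$ of
$\lambda$, we then have
\[
A_{\varpi_r}=\sum_{i=1}^r\lambda_i[\psi_i^*,\psi_i]
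+2\sum_{i=1}^{r-1}\psi_{i+1}\psi_i^*+\psi_1a+q\,b\,\psi_r^* .
\]
This is an element of $\mathfrak{so}_{2r+2}$ in a half-spin representation.
So $\g\subset\mathfrak{so}_{2r+2}$, and by the observation it suffices to
exclude $\rk\g=r$.

Consider the associated system in the vector representation, given by the
commutator with $A_{\varpi_r}$. Its residue at $q=0$ kills $b$, so its
monodromy has the eigenvalue $1$. The Zariski closure of the monodromy group
contains a torus of dimension $r$, which therefore fixes a nonzero vector. If
$\rk\g=r$ this torus is maximal, and every semisimple element of $\g$ has a
kernel in the vector representation.

On the other hand, apart from its diagonal terms, the commutator permutes the
basis cyclically up to nonzero scalars,
\[
\psi_r^*\to\dots\to\psi_1^*\to a\to\psi_1\to\dots\to\psi_r\to b\to\psi_r^* ,
\]
and the last two arrows carry a factor $q$. After the substitution
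$q=t^{r+1}$ and a diagonal gauge transformation, the matrix of the system is
$t$ times an invertible cyclic matrix, plus a constant. So the exponential
torus gives a semisimple element of $\g$ with no kernel, a contradiction.
\end{proof}

\section{Algebraic independence of values}\label{s:Siegel}

Let $P=B$ and $\lambda=0$. The common kernel of the residues at $q=0$ is
spanned by the point class. So the quantum Toda lattice has a unique power
series solution $S(q)$ with $S(0)=1$. For $SL_2$ it is $J_0(2\sqrt{-q})$, and
Siegel \cite{Si} proved that $S$ and $S'$ take algebraically independent
values at nonzero algebraic points.

\begin{thm}\label{t:Siegel}
There is a nonzero polynomial $\Delta$ with the following property. If
$q\in\overline\Q^{\,r}$ and $\Delta(q)\neq0$, then the values at $q$ of $S$
and all its partial derivatives generate a field of transcendence degree
$|W|$ if $N$ is odd, and $|W|-1$ if $N$ is even.
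\end{thm}

Some points must be excluded. For $SL_3$, for example, $\theta_1S=\theta_2S$
on the line $q_1=q_2$.

\begin{prop}\label{p:rays}
For $q$ outside a proper Zariski closed set, the Galois group of the ray
through $q$ is $\G$.
\end{prop}

\begin{proof}
By Theorem~\ref{t:GB}, $\G$ is connected and $\g$ is simple. We identify $\g$
with $\operatorname{Sym}^2V$ or $\bigwedge^2V$. For $q\in U$ the Lie algebra
of the group of the ray is nonzero, by Lemma~\ref{l:ray}. Suppose it has
dimension $k<\dim\g$. Its top exterior power is a stable line in
$\bigwedge^k\g$, spanned by a decomposable solution $v(t)$ of the
corresponding tensor system on the ray.

At $t=0$ the residue of this system is nilpotent. At $t=\infty$ its solutions
are described by Lemma~\ref{l:ray}, and it has no other singularities. It
follows that $v=e^{ct}p(t)$, where $c\in\C$ and $p$ is a polynomial vector of
degree at most $kN$. The set of $q$ admitting a nonzero decomposable solution
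of this form is constructible. We show that it is not dense.

If it is dense, we can choose $c$ and $p$ algebraically and holomorphically
on a small open subset of the slice $q_1=1$, and extend along the rays. On a
ball in $U$ this gives a nonzero decomposable section $v=e^{c(q)}p(q)$, with
$c$ and $p$ algebraic, which is flat along the rays. Write $v=Yf$, where $Y$
is the fundamental solution and $f$ takes values in $\bigwedge^k\g$. Then $f$
and all its $\theta$-derivatives are constant along the rays.

Let $V'$ be the span of the values of $f$. At each point of the ball $V'$ is
also spanned by the derivatives $\theta^mf$. The sections $Y\theta^mf$ are
covariant derivatives of $v$, so they are $e^{c}$ times algebraic sections.
Hence the subbundle $YV'$ is algebraic, and $V'$ is stable under $\g$.
Moreover, on a fixed ray every solution in $V'$ is one fixed exponential
$e^{ct}$ times an algebraic function. So the exponential torus of that ray
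acts on $V'$ by scalars. The elements of $\g$ acting by scalars form an
ideal, and therefore $\g$ acts trivially on $V'$. A nonzero decomposable
value of $f$ then defines an ideal of dimension $k$ in $\g$, which is
impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Siegel}]
Rietsch \cite[Sections 6--8]{R2} proved that the quantum Toda lattice is
solved by an integral over a compact torus,
\[
\frac1{(2\pi\sqrt{-1})^N}\int_{|a_1|=\dots=|a_N|=1}
e^{F_q(a)}\,\frac{da_1}{a_1}\cdots\frac{da_N}{a_N},\qquad
F_q=-\sum_{l=1}^Na_l+\sum_{i=1}^rq_if_i(a).
\]
Here the $f_i$ are Laurent polynomials over $\Q$, homogeneous of degree $-1$.
Differences in the normalization of the $q_i$ only multiply the $f_i$ by
rational constants. The integral is a power series with constant term $1$, so
it equals $S$. Therefore
\[
S(t\cdot q)=\sum_{k\ge0}\operatorname{CT}(F_q^k)\,\frac{t^k}{k!},
\]
where $\operatorname{CT}$ denotes the constant term in $a$.

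The polynomial $\operatorname{CT}(F_q^k)\in\Q[q]$ has degree at most $k/2$.
Its coefficients are bounded by $M^k$ and have common denominator $M^k$, for
a fixed integer $M$. So for algebraic $q$, the restrictions to the ray of $S$
and of all its $\theta$-derivatives are $E$-functions of $t$. By
Section~\ref{s:full}(1), the same is true of the components of the solution
$y$ with $\int_Xy=S$.

These components satisfy a first order linear system over
$\overline\Q[t,t\inv]$. By the Siegel--Shidlovskii theorem \cite{Sh}, the
transcendence degree over $\overline\Q$ of their values at $t=1$ equals their
transcendence degree over $\C(t)$. The latter is the dimension of the orbit
of $y$ under the Galois group of the ray. Choose $\Delta$ vanishing on the
complement of $U$ and on the exceptional set of Proposition~\ref{p:rays}. If
$\Delta(q)\ne0$, then by Theorem~\ref{t:GB} this group is $Sp_{|W|}$ for $N$
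odd and $SO_{|W|}$ for $N$ even. The orbit of a nonzero vector has dimension
$|W|$ in the first case and $|W|-1$ in the second. Finally, the components of
$y(q)$ and the derivatives of $S$ at $q$ generate the same field over
$\overline\Q$.
\end{proof}

\end{document}
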